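\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\W}{\mathcal W}
\newcommand{\Z}{\mathcal Z}
\newcommand{\dbar}{\bar\partial}
\newcommand{\one}{\mathbf 1}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{The sup-norm estimate for $\dbar$ on the Diederich--Forn\ae ss worm domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Cauchy--Riemann equation can be solved with a sup-norm estimate on every smooth Diederich--Forn\ae ss worm domain, whatever its winding. The solution operator is linear and also satisfies $L^p$ estimates. The same holds on every smoothly bounded domain in $\C^2$ which is locally the transversal holomorphic preimage of a convex, or lineally convex, domain of any dimension. On the worm there need not be a solution that is continuous up to the boundary, and when the total winding exceeds $\pi$ the canonical solution need not be bounded.
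\end{abstract}

\section{Introduction}

A bounded pseudoconvex domain $\Omega\subset\C^n$ is said to admit the sup-norm estimate for $\dbar$ if every bounded $\dbar$-closed $(0,1)$-form $f$ can be written as $\dbar u$ with $\|u\|_{L^\infty}\le C\|f\|_{L^\infty}$. In 1970, Henkin \cite{Hen1} and Grauert and Lieb \cite{GL} established this estimate on strictly pseudoconvex domains. It does not follow from smoothness and pseudoconvexity. Counterexamples were found by Sibony \cite{Sib} in $\C^3$ and by Berndtsson \cite{Ber} in $\C^2$, and recently Du \cite{Du} gave one with real analytic boundary in each dimension $n\ge3$.

In $\C^2$, the finite type case was settled by Fefferman and Kohn \cite{FK}; see also Forn\ae ss \cite{For} and Range \cite{Ran1}. On smooth convex domains of arbitrary type, Polking \cite{Pol} proved $L^p$ estimates for $1<p<\infty$, and Range \cite{Ran2} proved H\"older and BMO estimates. Sup-norm estimates on certain convex domains of infinite type were obtained by Forn\ae ss, Lee and Zhang \cite{FLZ} and by Khanh \cite{Kha}, under restrictions on the flatness of the boundary.

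The standard test case for the regularity theory of $\dbar$ is the worm domain of Diederich and Forn\ae ss \cite{DF}. Let $\mu>0$, and let $\eta:\R\to[0,\infty)$ be a smooth convex function whose zero set is $[-\mu,\mu]$. The worm is
\[
\W=\big\{(z,w)\in\C\times(\C\setminus\{0\}):\ |z-e^{i\tau}|^2<1-\eta(\tau)\big\},\qquad \tau=\log|w|^2. \tag{1.1}
\]
It is smoothly bounded and pseudoconvex, and its boundary contains the annulus $\{z=0,\ |\tau|\le\mu\}$. When the total winding $2\mu$ is large, $\overline{\W}$ has no Stein neighborhood basis. Barrett \cite{Bar}, following Kiselman \cite{Kis}, showed that the Bergman projection of $\W$ is unbounded on Sobolev spaces of high order. Christ \cite{Chr} showed that it does not preserve $C^\infty(\overline\W)$. A theorem of Beatrous \cite{Bea} gives H\"older estimates for data which vanish near the annulus. For general data the following question has, to our knowledge, remained open: {\it does the worm admit the sup-norm estimate for $\dbar$?} Our main theorem answers it.

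\begin{theorem}
Let $\W$ be any worm domain (1.1), and let $1<p_0<\infty$. There are a linear operator $T$, defined on the $\dbar$-closed forms in $L^{p_0}_{(0,1)}(\W)$, and a constant $C$ such that $\dbar Tf=f$ and
\[
\|Tf\|_{L^p(\W)}\le C\|f\|_{L^p_{(0,1)}(\W)},\qquad p_0\le p\le\infty. \tag{1.2}
\]
\end{theorem}

The proof uses only the following local property of $\W$. We write $R_j=\partial R/\partial Z_j$.

\begin{definition}
A bounded domain $\Omega\subset\C^2$ is admissible if for each $P\in\partial\Omega$ there are a neighborhood $U$ of $P$, an open set $B$ in some $\C^N$, a holomorphic map $H:U\to B$ and a real function $R\in C^\infty(B)$ such that

(i) the function $\rho=R\circ H$ satisfies $\Omega\cap U=\{\rho<0\}$ and $d\rho(P)\neq0$;

(ii) $R(Z)\ge0$ whenever $Y,Z\in B$, $R(Y)=0$ and $\sum_j R_j(Y)(Z_j-Y_j)=0$.
\end{definition}

Condition (ii) is local lineal convexity of $\{R<0\}$. It holds if $R$ is a convex function on a ball $B$. No type condition is imposed, and the maps $H$ at different points need not be related.

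\begin{theorem}
The conclusion of Theorem 1.1 holds on every admissible domain in $\C^2$.
\end{theorem}

Besides the worms, this covers the smoothly bounded domains in $\C^2$ that are lineally convex or locally biholomorphic to convex domains. The dimension cannot be raised, since Du's counterexample \cite[Theorem 1.1]{Du} is the transversal preimage of the unit ball under a polynomial map. We do not treat $p=1$, nor boundaries of low regularity as in \cite[Problem 3]{FoK}. For more information on worm domains, see the survey \cite{KP}.

The proof has a local part and a global part. The local part starts from Henkin's kernel \cite{Hen1}. We use the equation $\dbar f=0$ and an integration by parts to replace a singular integral by an absolutely convergent one. This device was used on product domains by Henkin \cite{Hen2}, by Dong, Pan and Zhang \cite{DPZ} and by Li \cite{Li}. Here it is combined with a cutoff whose size measures the turning of the supporting hyperplanes in $\C^N$. The local solutions gain no boundary regularity, so the usual patching by compact operators is not available. We glue them instead by a convergent iteration, in the tradition of Oka's gluing lemma \cite{Oka} and Leiterer's Theorem B for Banach coherent sheaves \cite{Lei}. The version needed here is proved in full.

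Section 2 gives the local formula solution, and Section 3 gives its estimates. Theorems 1.1 and 1.3 are proved in Section 4. In Section 5 we show that on the worm one can ask neither for a continuous solution nor, if $2\mu>\pi$, for the canonical one.

\section{A local formula solution}

In Sections 2--4, $\Omega$ is admissible and $p_0\in(1,\infty)$ is fixed. Derivatives are taken in the sense of distributions. For an open set $V\subset\C^2$, let $\Z(V)$ be the space of $\dbar$-closed forms in $L^{p_0}_{(0,1)}(\Omega\cap V)$. Thus $\Z=\Z(\C^2)$ consists of the closed forms on all of $\Omega$. A linear operator will be called {\it bounded} if it is bounded in the $L^p$ norms for all $p\in[p_0,\infty]$, with one constant. Its norm is the least such constant.

\subsection{The Bochner--Martinelli kernel}

Write $\dbar_j=\partial/\partial\bar x_j$. For $F=F_1d\bar x_1+F_2d\bar x_2$, put $DF=\dbar_1F_2-\dbar_2F_1$. Let
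\[
k_j(y)=\frac{\bar y_j}{\pi^2|y|^4},\qquad \beta(y)=k_1(y)\,d\bar x_2-k_2(y)\,d\bar x_1 .
\]
Then $\dbar_1k_1+\dbar_2k_2$ is the Dirac mass at $0$. Hence, if $g$, $F_1$, $F_2$ are distributions with compact support,
\[
D(\beta*g)=g,\qquad F=\dbar(k_1*F_1+k_2*F_2)+\beta*DF. \tag{2.1}
\]
Since $k_j$ is locally integrable, convolution with $k_j$ is a bounded operator on any bounded set.

\subsection{Support functions}

Fix $P\in\partial\Omega$, and let $H,R,\rho$ be as in Definition 1.2. After a complex affine change of variables in $\C^N$, we have $H(P)=0$ and $\partial R(0)=dZ_1$. Then $dH_1(P)=\partial\rho(P)\ne0$. So there are holomorphic coordinates $x=(x_1,x_2)$ centered at $P$ in which
\[
H(x)=(x_1,h(x)),\quad h(x)\in\C^{N-1},\qquad \rho(x)=2\Re x_1+O(|x|^2).
\]
We use these coordinates until the end of Section 3. They change local $L^p$ norms by factors bounded independently of $p$. From now on $U$ is a small bidisc centered at $0$. It will be shrunk finitely many times, which does not increase any constant already chosen.

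Define maps with values in $\C^{N-1}$ by
\[
\nu^0=\Big(\frac{R_2}{R_1},\dots,\frac{R_N}{R_1}\Big)\circ H,\qquad
\nu=\nu^0-\rho\,\frac{\dbar_1\nu^0}{\dbar_1\rho}.
\]
They are smooth near $0$, and
\[
\nu(0)=0,\qquad |\nu-\nu^0|+|\dbar_1\nu|\le C|\rho|. \tag{2.2}
\]
With the dot denoting the complex bilinear product, put
\begin{align*}
\Phi(\zeta,x)&=x_1-\zeta_1+\nu(\zeta)\cdot\big(h(x)-h(\zeta)\big), \tag{2.3}\\
\sigma(\zeta,x)&=|\rho(x)|+|\nu(\zeta)-\nu(x)|^2. \tag{2.4}
\end{align*}
The function $\Phi$ is holomorphic in $x$, and
\[
\Phi=x_1-\zeta_1+O(|\zeta|^2+|x|^2),\qquad
|\dbar_\zeta\Phi|\le C|x-\zeta|\,|\dbar\nu(\zeta)|. \tag{2.5}
\]
Part (i) of the next lemma is a complex version of a standard inequality for convex functions with Lipschitz gradient.

\begin{lemma}
If $U$ is small enough, then

(i) $\sigma(\zeta,x)\le C|\Phi(\zeta,x)|$ for $\zeta\in\partial\Omega\cap U$ and $x\in\Omega\cap U$;

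(ii) $|\rho(\zeta)|\le C\big(|\Phi(\zeta,x)|+\sigma(\zeta,x)^{1/2}\big)$ for $\zeta,x\in\Omega\cap U$.
\end{lemma}

\begin{proof}
(i) Let $Y=H(\zeta)$ and $X=H(x)$. For small $v\in\C^{N-1}$, consider the point
\[
Z=X+\big(-\Phi(\zeta,x)-\nu(\zeta)\cdot v,\ v\big).
\]
Since $\nu(\zeta)=\nu^0(\zeta)$, we have $\sum_jR_j(Y)(Z_j-Y_j)=0$. Condition (ii) of Definition 1.2 and Taylor's formula at $X$ give
\[
0\le R(Z)\le\rho(x)+2\Re(e\cdot v)+C_1\big(|\Phi|+|v|^2\big),\qquad
e=R_1(X)\big(\nu^0(x)-\nu(\zeta)\big).
\]
The vector $e$ is small when $U$ is small, so we may take $v=-\bar e/C_1$. This yields
\[
|\rho(x)|+|e|^2/C_1\le C_1|\Phi|.
\]
Since $R_1(X)$ is close to $1$, part (i) follows from (2.2).

(ii) Let $x^*$ be a point of $\partial\Omega$ nearest to $x$, so that $|x-x^*|\le C|\rho(x)|$. After shrinking $U$, we may apply (i) to the pair $(x^*,\zeta)$. Thus
\[
|\rho(\zeta)|\le C|\Phi(x^*,\zeta)|\le C|\Phi(x,\zeta)|+C|\rho(x)|.
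\]
Now use the identity $\Phi(x,\zeta)+\Phi(\zeta,x)=(\nu(\zeta)-\nu(x))\cdot(h(x)-h(\zeta))$.
\end{proof}

For fixed $x$, we shall replace $\zeta$ by the variables
\[
s=\Phi(\zeta,x),\qquad t=\zeta_2-x_2. \tag{2.6}
\]
By (2.5), the map $(\zeta,x)\mapsto(s,t,x)$ is a diffeomorphism near the origin. Write its inverse as $\zeta=(\xi(s,t,x),x_2+t)$. Choose a disc $\Delta\subset\C$ centered at $0$, and then shrink $U$, so that this inverse is smooth near the closure of $2\Delta\times2\Delta\times U$, and so that $s,t\in\Delta$ whenever $\zeta,x\in U$. Since $s=t=0$ at $\zeta=x$,
\[
|x-\zeta|\approx|s|+|t|,\qquad dV(\zeta)\approx dA(s)\,dA(t), \tag{2.7}
\]
uniformly in $x$. In these variables $\sigma$ is a Lipschitz function of $s\in\Delta$, with a constant $C_0$ independent of $t$ and $x$. By Lemma 2.1(i), we can fix $c>0$ such that
\[
4cC_0\le1,\qquad |\Phi|\ge3c\sigma\quad\text{on }(\partial\Omega\cap U)\times(\Omega\cap U). \tag{2.8}
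\]

\subsection{The formula}

Let $y=x-\zeta$. Integrating $dh$ along the segment from $\zeta$ to $x$, we write $\Phi=q_1y_1+q_2y_2$, where $q_j(\zeta,x)$ is smooth, and holomorphic in $x$. Where $\Phi\neq0$, Henkin's kernel is
\[
K(\zeta,x)=\frac{q_1\bar y_2-q_2\bar y_1}{\pi^2\,\Phi\,|y|^2}.
\]
The derivatives of $(q_1\bar y_2-q_2\bar y_1)/|y|^2$ with respect to $\bar x_1$ and $\bar x_2$ are $-\bar y_2\Phi/|y|^4$ and $\bar y_1\Phi/|y|^4$. Therefore
\[
\dbar_xK(\zeta,x)=\beta(x-\zeta). \tag{2.9}
\]
Choose $\theta\in C^\infty(\R)$ with $\theta=0$ on $(-\infty,1]$ and $\theta=1$ on $[2,\infty)$. Define
\[
\widetilde K(\zeta,x)=\theta\Big(\frac{|\Phi(\zeta,x)|}{c\,\sigma(\zeta,x)}\Big)K(\zeta,x),
\qquad \zeta\in U,\quad x\in\Omega\cap U. \tag{2.10}
\]
Since $\sigma\ge|\rho(x)|>0$, the cutoff vanishes near $\{\Phi=0\}$, and this set contains the diagonal. So $\widetilde K$ is smooth on $U\times(\Omega\cap U)$. By (2.8), it equals $K$ in a neighborhood of $(\partial\Omega\cap U)\times(\Omega\cap U)$.

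Fix $\chi\in C_0^\infty(U)$ with $\chi=1$ near $0$. For $f\in\Z$, put
\[
F=\one_\Omega\,\chi f,\qquad g=\one_\Omega\,\big(f_2\,\dbar_1\chi-f_1\,\dbar_2\chi\big),
\]
and for $x\in\Omega\cap U$ define
\[
T_0f(x)=\sum_{j=1}^2k_j*F_j(x)+\int_{\Omega\cap U}\Big(F_1\frac{\partial\widetilde K}{\partial\bar\zeta_2}
-F_2\frac{\partial\widetilde K}{\partial\bar\zeta_1}-g\widetilde K\Big)\,dV(\zeta). \tag{2.11}
\]

\begin{proposition}
For every $f\in\Z$, we have $\dbar T_0f=\chi f-\beta*g$ on $\Omega\cap U$.
\end{proposition}

\begin{proof}
Since $f$ is closed, the distribution $\Lambda=DF-g$ has compact support in $\partial\Omega\cap U$. The integral in (2.11) is $\langle\Lambda,\widetilde K(\cdot,x)\rangle$. As $\widetilde K=K$ near the support of $\Lambda$, (2.9) gives
\[
\dbar_x\langle\Lambda,\widetilde K(\cdot,x)\rangle=\langle\Lambda,\beta(x-\cdot)\rangle=\beta*\Lambda(x),\qquad x\in\Omega\cap U.
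\]
By (2.1), $\dbar T_0f=F-\beta*DF+\beta*\Lambda=F-\beta*g$ on $\Omega\cap U$.
\end{proof}

\section{Regularity of the local solution}

We have to estimate the kernel
\[
M(\zeta,x)=|\widetilde K(\zeta,x)|+|\dbar_\zeta\widetilde K(\zeta,x)|,\qquad \zeta,x\in\Omega\cap U.
\]
Recall that $s=\Phi$. Let $A=\{c\sigma\le|s|\}$ and $A'=\{c\sigma\le|s|\le2c\sigma\}$. The function $\Phi K$ is $O(|y|^{-1})$, and its $\zeta$-gradient is $O(|y|^{-2})$. The $\zeta$-gradient of the cutoff in (2.10) is at most $C\one_{A'}/|s|$. By (2.5), $|\dbar_\zeta(1/\Phi)|\le C|y||\dbar\nu(\zeta)|/|s|^2$. Consequently,
\[
M\le C\Big(\frac{\one_A}{|s|\,|y|^2}+\frac{\one_{A'}}{|s|^2|y|}
+\frac{\one_A\,|\dbar\nu(\zeta)|}{|s|^2}\Big)=C(M_1+M_2+M_3). \tag{3.1}
\]
The factor $|s|^{-2}$ just fails to be integrable. In $M_3$ this will be compensated by the following elementary fact.

\begin{lemma}
If $\varphi\in C^2(\overline{2\Delta})$ is real and $\epsilon>0$, then
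\[
\int_{\Delta\cap\{|\varphi|\le\epsilon\}}|\nabla\varphi|^2\,dA\le C\epsilon\,\|\varphi\|_{C^2(\overline{2\Delta})}.
\]
\end{lemma}

\begin{proof}
Take $\psi\in C^\infty_0(2\Delta)$ with $\psi\ge0$ and $\psi=1$ on $\Delta$. Let $G=\epsilon\arctan(\varphi/\epsilon)$. The left side is at most
\[
2\int\frac{\psi|\nabla\varphi|^2}{1+\varphi^2/\epsilon^2}\,dA
=2\int\psi\,\nabla G\cdot\nabla\varphi\,dA=-2\int G\operatorname{div}(\psi\nabla\varphi)\,dA,
\]
and $|G|\le\pi\epsilon/2$.
\end{proof}

\begin{proposition}
If $U$ is small enough, then
\[
\sup_{x\in\Omega\cap U}\int_{\Omega\cap U}M(\zeta,x)\,dV(\zeta)<\infty. \tag{3.2}
\]
\end{proposition}

\begin{proof}
Fix $x$ and use the variables (2.6). All constants below are independent of $x$. By (2.7), $M_1\le C|s|^{-3/2}|t|^{-3/2}$, which is integrable on $\Delta\times\Delta$.

For $M_2$, fix $t$, and let $\sigma_0>0$ be the value of $\sigma$ at $s=0$. On $A'$, (2.8) gives
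\[
|\sigma-\sigma_0|\le C_0|s|\le2cC_0\sigma\le\sigma/2.
\]
Hence $\frac23c\sigma_0\le|s|\le4c\sigma_0$. The integral of $|s|^{-2}$ over this annulus is $2\pi\log6$. So
\[
\int M_2\,dV\le C\int_\Delta|t|^{-1}dA(t)\le C.
\]

For $M_3$, put $m(s,t)=\nu(\xi(s,t,x),x_2+t)-\nu(x)$. For $\zeta\in\Omega\cap U$ with $(\zeta,x)\in A$, Lemma 2.1(ii), (2.2) and (2.4) give
\[
|m|\le C|s|^{1/2},\qquad |\dbar_1\nu(\zeta)|\le C|\rho(\zeta)|\le C|s|^{1/2}. \tag{3.3}
\]
Differentiating the identity $\Phi((\xi,x_2+t),x)=s$ with respect to $\bar t$, we obtain
\[
\Phi_{\zeta_1}\,\xi_{\bar t}+\Phi_{\bar\zeta_1}\,\overline{\xi_t}+\Phi_{\bar\zeta_2}=0.
\]
Since $\Phi_{\zeta_1}$ is close to $-1$, (2.5) shows that $|\xi_{\bar t}|\le C|y||\dbar\nu(\zeta)|$. On the other hand,
\[
m_{\bar t}=\nu_{\zeta_1}\,\xi_{\bar t}+\nu_{\bar\zeta_1}\,\overline{\xi_t}+\nu_{\bar\zeta_2}.
\]
It follows that $|\dbar\nu|\le|m_{\bar t}|+C|\dbar_1\nu|+C|y||\dbar\nu|$ at $\zeta$. If $U$ is small, the last term can be absorbed. With (3.3), this gives
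\[
|\dbar\nu(\zeta)|\le C\big(|\nabla_tm|+|s|^{1/2}\big)\quad\text{on }A. \tag{3.4}
\]
The functions $m(s,\cdot)$ are uniformly bounded in $C^2(\overline{2\Delta})$. Apply Lemma 3.1, with $\epsilon=C|s|^{1/2}$, to the real and imaginary parts of their components. By the Cauchy--Schwarz inequality,
\[
\int_{\{t\in\Delta:\ |m(s,t)|\le C|s|^{1/2}\}}|\nabla_tm|\,dA(t)\le C|s|^{1/4}.
\]
Together with (3.3) and (3.4), this yields
\[
\int_{\Omega\cap U}M_3\,dV\le C\int_\Delta\frac{|s|^{1/4}+|s|^{1/2}}{|s|^2}\,dA(s)<\infty. \qedhere
\]
\end{proof}

\begin{proposition}
If $U$ is small enough, the integral operator with kernel $M$ is continuous on $L^p(\Omega\cap U)$ for $1<p<\infty$.
\end{proposition}

\begin{proof}
On $A$ we have $|\Phi|\ge c|\rho(x)|$. So (3.1) and (2.7) imply
\[
M(\zeta,x)\le\frac{C}{|\zeta_2-x_2|\,\big(|\Phi(\zeta,x)|+|\rho(x)|\big)^2}. \tag{3.5}
\]
By (2.5) and the implicit function theorem, the set $\{\Phi=0\}$ is a smooth graph $x_1=\gamma(\zeta,x_2)$ near the origin. Moreover, $\gamma=\zeta_1+O(|\zeta|^2+|x_2|^2)$ and $|\Phi|\approx|x_1-\gamma|$.

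Fix $x_2$ and $\zeta_2$, and let $\Theta(z)=(\rho(z,x_2),\Im z)\in\R^2$. For small $U$, the two maps
\[
x_1\mapsto(a,b)=\Theta(x_1),\qquad \zeta_1\mapsto(a',b')=\Theta(\gamma(\zeta,x_2))
\]
are $C^1$-close to $z\mapsto(2\Re z,\Im z)$. Hence they are bi-Lipschitz, uniformly in $x_2$ and $\zeta_2$. In these variables,
\[
\big(|\Phi|+|\rho(x)|\big)^{-2}\le C\big(|a|+|a'|+|b-b'|\big)^{-2}.
\]
The last kernel defines a continuous operator on $L^p(\R^2)$. Indeed, Young's inequality in $b$ reduces it to the kernel $2/(|a|+|a'|)$ on $\R$, to which Hilbert's inequality applies. The remaining factor $|\zeta_2-x_2|^{-1}$ in (3.5) is locally integrable on $\C$. Minkowski's and Young's inequalities in the second variable finish the proof.
\end{proof}

We call an open set $V\subset\C^2$ {\it good} if there is a bounded operator $T:\Z\to L^{p_0}(\Omega\cap V)$ such that $\dbar Tf=f$ on $\Omega\cap V$.

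\begin{theorem}
Every point $P\in\C^2$ has a good neighborhood.
\end{theorem}

\begin{proof}
Let $P\in\partial\Omega$. Propositions 3.2 and 3.3 and the Riesz--Thorin theorem show that $T_0$ is bounded. Choose bidiscs $V\Subset V'$ centered at $0$, with $\chi=1$ near $\overline{V'}$. Then $g=0$ near $\overline{V'}$. So $\beta*g$ is smooth there, it is closed there by (2.1), and each of its derivatives is bounded on $V'$ by $C\|f\|_{L^1}$. The iterated Cauchy transforms of the Dolbeault--Grothendieck lemma give a function $T_1f$ on $V$, linear in $f$, with
\[
\dbar T_1f=\beta*g,\qquad \sup_V|T_1f|\le C\|f\|_{L^1}.
\]
By Proposition 2.2, the operator $T_0+T_1$ shows that $V$ is good.

If $P\in\Omega$, take $\chi\in C_0^\infty(\Omega)$ and argue in the same way, omitting the integral in (2.11). If $P\notin\overline\Omega$, there is nothing to prove.
\end{proof}

\section{Proof of Theorems 1.1 and 1.3}

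We return to the standard coordinates of $\C^2$, still written $x=(x_1,x_2)$. A {\it box} is a product of two rectangles in $\C$ with sides parallel to the axes. For a closed box $Q$, let $Q^r$ be the open box obtained by lengthening each of its four intervals by $r$ at both ends.

\subsection{Approximate solutions}

The first lemma expresses a locally defined closed form in terms of globally defined ones.

\begin{lemma}
Let $V\Subset W$ be open boxes. There are a product $\Gamma=\Gamma_1\times\Gamma_2$ of two rectangular contours and bounded operators $E_\lambda:\Z(W)\to\Z$, norm continuous in $\lambda\in\Gamma$, such that for $f\in\Z(W)$
\[
f=\int_\Gamma\kappa_\lambda\,E_\lambda f\,d\lambda\quad\text{on }\Omega\cap V,\qquad
\kappa_\lambda(x)=\frac{1}{(2\pi i)^2(\lambda_1-x_1)(\lambda_2-x_2)}. \tag{4.1}
\]
The functions $\kappa_\lambda$ are holomorphic and uniformly bounded on $V$.
\end{lemma}

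\begin{proof}
Write $V=V_1\times V_2$ and $W=W_1\times W_2$. Let $\Gamma_j$ be the boundary of a closed rectangle in $W_j$ whose interior contains $\overline{V_j}$. Choose $\chi_j\in C_0^\infty(W_j)$ equal to $1$ near this rectangle.

Extend $\chi_1(x_1)f$ by zero to $\Omega\cap(\C\times W_2)$. On that set $D(\chi_1f)=g$, where $g=\one_{\Omega\cap W}f_2\,\dbar_1\chi_1$. For $\lambda_1\in\Gamma_1$, put
\[
E^1_{\lambda_1}f=\chi_1f+(\lambda_1-x_1)\,\beta*g_{\lambda_1},\qquad
g_{\lambda_1}(\zeta)=\frac{g(\zeta)}{\zeta_1-\lambda_1}.
\]
By (2.1), this form is closed on $\Omega\cap(\C\times W_2)$. Thus $E^1_{\lambda_1}:\Z(W)\to\Z(\C\times W_2)$ is bounded, and it is norm continuous in $\lambda_1$. On the support of $g$ the point $\zeta_1$ lies outside $\Gamma_1$, so $\int_{\Gamma_1}g_{\lambda_1}\,d\lambda_1=0$. Therefore
\[
\frac1{2\pi i}\int_{\Gamma_1}\frac{E^1_{\lambda_1}f}{\lambda_1-x_1}\,d\lambda_1=f\quad\text{on }\Omega\cap(V_1\times W_2).
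\]
The same construction in $x_2$ gives operators $E^2_{\lambda_2}:\Z(\C\times W_2)\to\Z$, which satisfy the corresponding identity on $\Omega\cap(\C\times V_2)$. Take $E_\lambda=E^2_{\lambda_2}E^1_{\lambda_1}$.
\end{proof}

In particular, if $V$ is good, with operator $T$, then
\[
f\longmapsto\int_\Gamma\kappa_\lambda\,TE_\lambda f\,d\lambda \tag{4.2}
\]
is a bounded solution operator for $\dbar$ from $\Z(W)$ to $L^{p_0}(\Omega\cap V)$. Lemma 4.1 also allows us to correct approximate solutions.

\begin{lemma}
Let $V\Subset W$ be open boxes. Suppose that for every $\delta>0$ there is a bounded operator $T:\Z\to L^{p_0}(\Omega\cap W)$ such that $Sf=f-\dbar Tf$ defines a bounded operator $S:\Z\to\Z(W)$ of norm at most $\delta$. Then $V$ is good.
\end{lemma}

\begin{proof}
Let $S_\lambda=E_\lambda S:\Z\to\Z$. Choose $\delta$ so small that
\[
\int_\Gamma\sup_V|\kappa_\lambda|\ \|S_\lambda\|\,|d\lambda|\le\frac12.
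\]
By (4.1), every $f\in\Z$ satisfies
\[
f=\dbar Tf+\int_\Gamma\kappa_\lambda S_\lambda f\,d\lambda\quad\text{on }\Omega\cap V. \tag{4.3}
\]
Since $S_\lambda f$ again belongs to $\Z$, this identity can be iterated without shrinking $V$. Put $u_0=Tf$ and
\[
u_k=\int_{\Gamma^k}\kappa_{\lambda^1}\cdots\kappa_{\lambda^k}\;TS_{\lambda^k}\cdots S_{\lambda^1}f\;d\lambda^1\cdots d\lambda^k,\qquad k\ge1.
\]
Then $\|u_k\|_{L^p(\Omega\cap V)}\le2^{-k}\|T\|\,\|f\|_{L^p(\Omega)}$ for $p_0\le p\le\infty$. The functions $\kappa_\lambda$ are holomorphic, so $k$ applications of (4.3) give
\[
f-\dbar(u_0+\dots+u_{k-1})=\int_{\Gamma^k}\kappa_{\lambda^1}\cdots\kappa_{\lambda^k}\;S_{\lambda^k}\cdots S_{\lambda^1}f\;d\lambda^1\cdots d\lambda^k.
\]
The right side has norm at most $2^{-k}\|f\|_{L^p(\Omega)}$ in $L^p(\Omega\cap V)$. Hence $f\mapsto\sum_{k\ge0}u_k$ is a bounded solution operator on $\Omega\cap V$.
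\end{proof}

\subsection{Proof of Theorem 1.3}

\begin{lemma}
Suppose that a hyperplane parallel to a face cuts the closed box $Q$ into two closed boxes $Q_+$ and $Q_-$. If both have good neighborhoods, then so does $Q$.
\end{lemma}

\begin{proof}
We have $Q_\pm=Q\cap\{\pm\Re\ell\ge0\}$, where $\ell=x_j-a$ or $\ell=-ix_j-a$ with $a\in\R$. Note that $Q_\pm^r=Q^r\cap\{\pm\Re\ell>-r\}$. Choose $\epsilon>0$ so that $Q_+^{4\epsilon}$ and $Q_-^{4\epsilon}$ are good. By the definition and by (4.2), there are bounded solution operators
\[
T_+:\Z\to L^{p_0}(\Omega\cap Q_+^{4\epsilon}),\qquad
T_-:\Z(Q_-^{4\epsilon})\to L^{p_0}(\Omega\cap Q_-^{2\epsilon}).
\]
Let $\psi_\pm$ be smooth functions of $\Re\ell$ such that
\[
\psi_+=\begin{cases}0,&\Re\ell\le-2\epsilon,\\ 1,&\Re\ell\ge-\epsilon,\end{cases}
\qquad
\psi_-=\begin{cases}1,&\Re\ell\le0,\\ 0,&\Re\ell\ge\epsilon.\end{cases}
\]
For $f\in\Z$, the form
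\[
f'=f-\dbar(\psi_+T_+f)=(1-\psi_+)f-(T_+f)\,\dbar\psi_+
\]
belongs to $\Z(Q^{4\epsilon})$, and it vanishes where $\Re\ell>-\epsilon$. The map $f\mapsto f'$ is bounded. For a positive integer $n$, put
\[
v=e^{-n\ell}\,T_-\big(e^{n\ell}f'\big),\qquad T^{(n)}f=\psi_+T_+f+\psi_-v.
\]
Then $T^{(n)}:\Z\to L^{p_0}(\Omega\cap Q^{2\epsilon})$ is bounded. Since $\dbar v=f'$ and $\psi_-f'=f'$,
\[
f-\dbar T^{(n)}f=-v\,\dbar\psi_-.
\]
We have $|e^{n\ell}|\le e^{-n\epsilon}$ on the support of $f'$, and $|e^{-n\ell}|\le1$ on the support of $\dbar\psi_-$. Hence
\[
\|f-\dbar T^{(n)}f\|_{L^p(\Omega\cap Q^{2\epsilon})}\le Ce^{-n\epsilon}\|f\|_{L^p(\Omega)},\qquad p_0\le p\le\infty,
\]
where $C$ does not depend on $n$ or $p$. By Lemma 4.2, $Q^\epsilon$ is good.
\end{proof}

Now let $Q$ be a closed box containing $\overline\Omega$. By Theorem 3.4 and compactness, every cell of a sufficiently fine rectangular grid in $Q$ has a good neighborhood. We join the cells by Lemma 4.3, in one real direction after another. It follows that $Q$ has a good neighborhood. Since $\Omega\subset Q$, Theorem 1.3 is proved. \qed

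\subsection{Proof of Theorem 1.1}

It remains to check that $\W$ is admissible. By (1.1), $\W$ is defined by the function
\[
r=|z|^2-2\Re(ze^{-i\tau})+\eta(\tau). \tag{4.4}
\]
If $r=0$ and $\partial r/\partial z=0$, then $z=e^{i\tau}$ and $\eta(\tau)=1$. At such a point $\partial r/\partial\tau=\eta'(\tau)$, which is nonzero by convexity. So $dr\neq0$ on $\partial\W$.

Near a point $P\in\partial\W$, choose a branch of $\log w=\tau/2+i\arg w$, and use it to define powers of $w$. Let
\[
H(z,w)=\big(zw^{-2i},\ zw^{-i},\ w^{-2i}\big)\in\C^3.
\]
Here $w^{-2i}=e^{2\arg w}e^{-i\tau}$. On a small ball $B$ centered at $H(P)$, choose the branch of $\arg Z_3$ whose pullback by $H$ is $-\tau$. Put
\[
R(Z)=-2\Re Z_1+|Z_2|^2+|Z_3|\,\eta(-\arg Z_3). \tag{4.5}
\]
Then $R\circ H=e^{2\arg w}\,r$ near $P$, which gives condition (i) of Definition 1.2.

The last term of (4.5) is homogeneous of degree one in $Z_3$. Its real Hessian has the eigenvalues $0$ and $(\eta+\eta'')(-\arg Z_3)/|Z_3|$, and both are nonnegative. Hence $R$ is convex on $B$, which gives condition (ii). Theorem 1.1 now follows from Theorem 1.3. \qed

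\section{Remarks}

We show that Theorem 1.1 cannot be improved in two natural ways. For $a>0$, let
\[
\mathcal D_a=\{(z,w):\ \Re(ze^{-i\tau})>0,\ |\tau|<a\}.
\]
By (4.4), we can fix $a>\mu$ with $\W\subset\mathcal D_a$. The function $L=\operatorname{Log}(ze^{-i\tau})+i\tau$ is a continuous, hence holomorphic, branch of $\log z$ on $\mathcal D_a$. Its imaginary part is bounded.

The first example adapts Stein's example in \cite{Ker}. It excludes every H\"older estimate for bounded data.

\begin{proposition}
On every worm $\W$ there is a bounded $\dbar$-closed $(0,1)$-form $f$ such that $\dbar u=f$ has no solution in $C(\overline\W)$.
\end{proposition}

\begin{proof}
The function $g=we^{iL/2}$ is bounded and holomorphic on $\W$. Let $f=\dbar(\tau g)=g\,d\bar w/\bar w$. Fix a small $\delta>0$. For small $\epsilon>0$, the analytic disc $\{(\epsilon w^{2i},w):|w-1|\le\delta\}$ lies in $\W$, and $g=\epsilon^{i/2}$ on it. If $\dbar u=f$, then $u-\tau g$ is holomorphic. Therefore
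\[
\int_{|w-1|=\delta}u(\epsilon w^{2i},w)\,dw=\epsilon^{i/2}\int_{|w-1|=\delta}\log|w|^2\,dw=2\pi i\delta^2\epsilon^{i/2}.
\]
The right side has no limit as $\epsilon\to0$. So $u\notin C(\overline\W)$.
\end{proof}

The canonical solution is the solution orthogonal to the holomorphic functions in $L^2(\W)$. The next proof uses the dilation and Fourier transform method of Kiselman \cite{Kis} and Barrett \cite{Bar}.

\begin{proposition}
If $2\mu>\pi$, there is a bounded $\dbar$-closed $(0,1)$-form on $\W$ whose canonical solution is unbounded.
\end{proposition}

\begin{proof}
Suppose not. The canonical solution operator is continuous on $L^2$, so by the closed graph theorem it is continuous on $L^\infty$. Thus the Bergman projection $\mathcal P$ of $\W$ satisfies
\[
\|\mathcal Pu\|_{L^\infty}\le\|u\|_{L^\infty}+C\|\dbar u\|_{L^\infty}. \tag{5.1}
\]
Take any $\phi\in C_0^\infty(-\mu,\mu)$, and put $u=\phi(\tau)(1+ze^{-i\tau})^{-2}$. This function is bounded and square integrable on $\mathcal D_a$, and $\dbar u$ is a bounded multiple of $d\bar w$. Let $h_n$ be the Bergman projection of $u$ on
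\[
\W_n=\{(nz,w):(z,w)\in\W\}=\{|z|^2/n+n\eta(\tau)<2\Re(ze^{-i\tau})\}\subset\mathcal D_a.
\]
Applying (5.1) to $u(nz,w)$, we see that the $h_n$ are uniformly bounded. Their $L^2$ norms are also bounded.

The domains $\W_n$ eventually contain each compact subset of $\mathcal D_\mu$, and $\one_{\W_n}\to\one_{\mathcal D_\mu}$ almost everywhere. Hence a subsequence of $\one_{\W_n}h_n$ converges, almost everywhere and weakly in $L^2(\mathcal D_a)$, to $\one_{\mathcal D_\mu}h$, where $h$ is bounded and holomorphic on $\mathcal D_\mu$. In the limit, $u-h$ is orthogonal over $\mathcal D_\mu$ to every holomorphic function in $L^2(\mathcal D_a)$. In particular,
\[
\int_{\mathcal D_\mu}(u-h)\,\overline{e^{-L}e^{-(L-t)^2}}\,dV=0,\qquad t\in\R. \tag{5.2}
\]

Like $u$, the function $h$ is invariant under rotations of $w$. It is therefore constant on the level sets of $L$, which are annuli. So $e^Lh=b(L)$, where $b$ is holomorphic on the strip $|\Im L|<\mu+\pi/2$ and square integrable on each narrower strip. Also,
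\[
e^Lu=\phi(\tau)e^{i\tau}G(L-i\tau),\qquad G(\alpha)=\frac1{4\cosh^2(\alpha/2)}.
\]
With $L=\alpha+i\vartheta$, equation (5.2) becomes
\[
\int_{-\mu}^\mu e^\tau\int_{\tau-\pi/2}^{\tau+\pi/2}\int_\R
\big(\phi(\tau)e^{i\tau}G(L-i\tau)-b(L)\big)\,\overline{e^{-(L-t)^2}}\,d\alpha\,d\vartheta\,d\tau=0.
\]
Let $\hat b(\xi)=\int_\R b(\alpha)e^{-i\xi\alpha}d\alpha$. The transform of $b(\cdot+i\vartheta)$ is $e^{-\xi\vartheta}\hat b(\xi)$, and $\hat G(\xi)=\pi\xi/\sinh\pi\xi$. Apply Plancherel's theorem in $\alpha$. The integral in $\vartheta$ then produces the factor $e^{-2\xi\tau}\sinh(\pi\xi)/\xi$. Since $t$ is arbitrary and the transform of a Gaussian has no zeros, we obtain
\[
\hat b(\xi)\int_{-\mu}^\mu e^{(1-2\xi)\tau}\,d\tau
=\frac{\pi\xi}{\sinh\pi\xi}\int_{-\mu}^\mu\phi(\tau)e^{(1+i-\xi)\tau}\,d\tau \tag{5.3}
\]
for almost every real $\xi$.

Now $b\in L^2(\R)$, and $|b(\alpha)|\le Ce^{\alpha}$ because $h$ is bounded. So $\hat b$ is the sum of a function in the Hardy space $H^2$ of the lower half-plane and a function holomorphic for $\Im\xi>-1$. By boundary uniqueness, (5.3) holds on the strip $-1<\Im\xi<0$. Since $2\mu>\pi$, this strip contains $\xi_0=\frac12-\frac{i\pi}{2\mu}$, where the integral on the left vanishes. Hence
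\[
\int_{-\mu}^{\mu}\phi(\tau)e^{(1+i-\xi_0)\tau}\,d\tau=0
\]
for every $\phi\in C_0^\infty(-\mu,\mu)$. This is a contradiction.
\end{proof}

\end{document}
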